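\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\hh}{\mathcal H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\Sm}{\mathcal N^+}
\newcommand{\de}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Density of reproducing kernel Hilbert spaces and Krein's condition in several variables}
\author{Claude}
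\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when a translation invariant kernel on $\R^d$ that is not universal can still approximate every function in $L^2(\mu)$. We consider bounded or convex spectra with interior points, and densities $e^{-\Omega}$ in a class containing all Gaussian convolutions. Approximation is possible if and only if Krein's logarithmic integral diverges along a family of analytic discs attached to $\R^d$. For the same densities, this solves Bernstein's approximation problem and the determinacy question for the moment problem in every dimension.
\end{abstract}

\section{Introduction}

A kernel method can learn only those target functions that its hypothesis space approximates. If the inputs are drawn from a probability measure $\mu$ and the outputs lie in a Hilbert space $\Y$, one therefore needs to know whether the reproducing kernel Hilbert space $\hh_K$ is dense in $L^2(\mu;\Y)$. Carmeli, De Vito, Toigo and Umanit\`a \cite{cdtu} call $K$ \emph{universal} when this holds for all $\mu$, and \emph{compact-universal} when it holds for all compactly supported $\mu$, see also \cite{mxz,sfl}. They prove that a universal translation invariant kernel has full spectrum, and they observe that the sinc kernel is compact-universal but not universal. This leaves open for which measures such a kernel works.

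The question amounts to the completeness in $L^2(\mu)$ of the exponentials with frequencies in the spectrum. When the spectrum shrinks to a point, exponentials become polynomials, and one meets Bernstein's approximation problem \cite{bern} and the moment problem. On the line these subjects have a complete theory. Its starting point is Krein's theorem \cite{krein}: if $\mu$ has density $e^{-\Omega}$, then approximation requires
\begin{equation}\label{krein}
\int_\R\frac{\Omega(t)}{1+t^2}\de t=\infty .
\end{equation}
Necessary and sufficient conditions are due, among others, to Hamburger, M.~Riesz, Mergelyan, de Branges and Poltoratski, see \cite{akh,koosis,pol1,pol2}.

In several variables much less is known. The usual criteria are only sufficient, and they reduce the problem to one variable by means of marginals, fibres, or radial and product weights \cite{nuss,pet,dejeu,ps,ds}. A sufficient condition for indeterminacy is given in \cite{roybal}. Moreover, determinacy and the various forms of polynomial density are inequivalent in general \cite{bt,ps}. To our knowledge, no necessary and sufficient version of (\ref{krein}) was known on $\R^d$, even for Lipschitz $\Omega$.

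We give such a version and apply it to three problems:
\begin{itemize}
\item density of $\hh_K$ for translation invariant operator valued kernels;
\item weighted polynomial approximation on $\R^d$;
\item determinacy of the multidimensional moment problem.
\end{itemize}
We assume that $\Omega(x+a)\le C(1+\Omega(x)+|a|^N)$. This imposes no symmetry, monotonicity or convexity. It holds if $\Omega$ is Lipschitz, if its Hessian is bounded above, and if $\mu$ is obtained by adding Gaussian noise to an arbitrary distribution. The condition replacing (\ref{krein}) is
\[
\int_0^{2\pi}\Omega\big(\gamma(e^{it})\big)\de t=\infty
\]
for all holomorphic maps $\gamma$ from the unit disc into $\C^d$, of a suitable class, with real boundary values and non-real centre. For polynomials the class is the Smirnov class. For bounded spectra with interior points, the boundary functions are the Hilbert transforms of singular $\R^d$-valued measures.

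The analytic core of the paper is Section~\ref{seccurves}. It is not hard to see that a disc with finite integral prevents approximation. For the converse we extend $\Omega$ to $\C^d$ by adding the penalty $|\im z|^N$, and we take a plurisubharmonic envelope $V$ of the extension. If $V\ge|\im z|^N$ everywhere, H\"ormander's estimates produce the approximants. Otherwise we build an almost extremal disc for $V$, and the theorem of M.~Riesz on conjugate functions moves its boundary onto $\R^d$ while keeping its centre off $\R^d$.

Several ingredients come from earlier work. The use of H\"ormander's estimates in weighted approximation goes back to Taylor \cite{taylor}, Sibony \cite{sib}, and Ferrier and Sibony \cite{fs}. The description of envelopes by discs, and the way we glue discs, are due to Poletsky \cite{poletsky} and to Bu and Schachermayer \cite{bs}. On the line, Benedicks and Koosis replaced the Poisson measure in (\ref{krein}) by a harmonic measure, see \cite{koosis,borsod}. The distribution of the boundary values of $\gamma$ plays this role here.

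Section~\ref{secmain} contains the main results. Theorem~\ref{kernels} characterizes the density of $\hh_K$. It also shows that failure is total: if $\hh_K$ is not dense, then no nonzero compactly supported target can be approximated. Theorem~\ref{moments} treats polynomials. For our measures, determinacy, density in $L^p$ and weighted uniform density turn out to be the same property, and the criteria of Hamburger and Mergelyan extend to $\R^d$. Without the assumption on $\Omega$ we obtain sufficient conditions only.

Finally, Section~\ref{secex} shows that straight lines are enough for a class of symmetric unimodal densities. This class includes determinate measures all of whose projections are indeterminate. We also construct a Lipschitz $\Omega$ for which straight lines are not enough.

\section{Background}

\subsection{Notations and assumptions}

Points of $\C^d$ are written $z=x+iy$. For $\xi\in\R^d$ we set $e_\xi(z)=e^{i\xi\cdot z}$, where $\xi\cdot z=\sum_k\xi_kz_k$. We denote by $\D$ the unit disc, by $\T$ its boundary and by $m$ the normalized Lebesgue measure on $\T$. If $f$ is defined on $\D$, then $f_r(w)=f(rw)$ for $w\in\T$, and $f^*=\lim_{r\to1}f_r$. We abbreviate plurisubharmonic to psh. The constant $C$ may change from line to line.

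Let $\Y\neq\{0\}$ be a complex separable Hilbert space. As in \cite[Section~5.1]{cdtu}, we consider the kernels
\[
K(x,t)=\int_{\R^d}e_\xi(x-t)B(\xi)\de\hat\nu(\xi),
\]
where $\hat\nu$ is a positive Radon measure and $B$ is a weakly integrable function with values in the bounded positive operators on $\Y$. It is shown there that $\hh_K$ consists of the weak integrals
\begin{equation}\label{feature}
f(x)=\int_{\R^d}e_\xi(x)B(\xi)^{1/2}g(\xi)\de\hat\nu(\xi),\qquad g\in L^2(\hat\nu;\Y).
\end{equation}
We say that $K$ \emph{has spectrum} $\Lambda$ if $\supp\hat\nu=\Lambda$ and $B(\xi)$ is injective $\hat\nu$-almost everywhere. Every continuous scalar translation invariant kernel has a spectrum, by Bochner's theorem. For the sinc kernel it is a cube. Translating the spectrum multiplies $\hh_K$ by a character, which does not affect density.

\subsection{Regular measures}

\begin{definition}
A Borel function $\Omega:\R^d\to[0,\infty)$ is \emph{regular} if there are $C>0$ and an integer $N\ge2$ such that
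\begin{equation}\label{reg}
\Omega(x+a)\le C\big(1+\Omega(x)+|a|^N\big),\qquad x,a\in\R^d .
\end{equation}
A probability measure $\mu$ is \emph{regular with potential} $\Omega$ if ${\rm d}\mu=c\,e^{-\Omega}{\rm d}x$ with $\Omega$ regular and $c>0$.
\end{definition}

\begin{lemma}\label{lip}
Let $\Omega$ be regular.
\begin{itemize}
\item[\rm(i)] There is a $1$-Lipschitz function $\omega\ge0$ with $\omega^N\le\Omega\le C(1+\omega^N)$.
\item[\rm(ii)] If $\Omega$ is the potential of $\mu$, then $\Omega(x)\to\infty$ as $|x|\to\infty$. If moreover all moments of $\mu$ are finite, then
\begin{equation}\label{growth}
\lim_{|x|\to\infty}\Omega(x)/\log|x|=\infty .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
For (i) take $\omega(x)=\inf_t\big(\Omega(t)^{1/N}+|x-t|\big)$. For (ii), by (\ref{reg}) the unit ball centred at $x$ has measure at least $C^{-1}e^{-C\Omega(x)}$. This measure tends to $0$, and it is $O(|x|^{-k})$ for all $k$ when the moments are finite.
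\end{proof}

\begin{example}\label{exreg}
The following functions are regular:
\begin{itemize}
\item[\rm(i)] nonnegative Lipschitz functions;
\item[\rm(ii)] nonnegative $C^2$ functions with Hessian at most $MI$, where $M>0$;
\item[\rm(iii)] for any probability measure $\nu$ and any $t>0$, the potential
\[
\Omega_t(x)=-\log\int e^{-|x-a|^2/2t}\de\nu(a)
\]
of the convolution $\nu_t$ of $\nu$ with the Gaussian of covariance $tI$.
\end{itemize}
\end{example}
\begin{proof}
Item (i) is obvious. In (ii), Taylor's formula and $\Omega\ge0$ give $|\nabla\Omega|^2\le2M\Omega$, whence $\Omega(x+a)\le2\Omega(x)+M|a|^2$. In (iii), Jensen's inequality gives
\begin{equation}\label{noise}
\Omega_t\le\Omega_s\le(t/s)\,\Omega_t,\qquad 0<s<t .
\end{equation}
Hence $\Omega_t(x+a)\le\Omega_{t/2}(x)+|a|^2/t\le2\Omega_t(x)+|a|^2/t$.
\end{proof}

\subsection{Tools from complex analysis}

The \emph{Smirnov class} $\Sm$ consists of the holomorphic maps $f:\D\to\C^d$ for which the functions $\log(1+|f_r|)$, $r<1$, are uniformly integrable. A \emph{polynomial disc} is a polynomial map $\C\to\C^d$. We shall use four classical results.

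\begin{itemize}
\item[(A)] (See \cite{duren,yan}.) The class $\Sm$ is a vector space containing all the Hardy spaces $H^p$, $p>0$. It is complete for the metric $\int\log(1+|f^*-g^*|)\de m$, and convergence in this metric implies locally uniform convergence. If $f\in\Sm$ and $f^*$ is bounded, then $f$ is bounded.
\item[(B)] (M.~Riesz and Kolmogorov, see \cite{duren}.) If $1<p<\infty$ and $b\in L^p(m;\R^d)$, there is $g\in H^p$ with $\im g^*=b$. If $f$ is holomorphic and $\sup_r\int|\im f_r|\de m<\infty$, then $f\in H^p$ for all $p<1$.
\item[(C)] (Poletsky \cite{poletsky}, Bu and Schachermayer \cite{bs}.) If $\varphi:\C^d\to[0,\infty)$ is continuous, then
\[
z\mapsto\inf\Big\{\int_\T\varphi(f)\de m\ \Big|\ f\text{ polynomial disc},\ f(0)=z\Big\}
\]
is a psh minorant of $\varphi$.
\item[(D)] (H\"ormander \cite[Theorem~4.4.2]{horm}.) If $\varphi$ is psh on $\C^d$ and $\alpha$ is a $\bar\partial$-closed $(0,1)$-form with $\int|\alpha|^2e^{-\varphi}<\infty$, then $\bar\partial v=\alpha$ has a solution with
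\[
\int_{\C^d}|v|^2e^{-\varphi}(1+|z|^2)^{-2}\le\int_{\C^d}|\alpha|^2e^{-\varphi}.
\]
\end{itemize}

\section{Real curves and weighted approximation}\label{seccurves}

For a set $\Lambda\subset\R^d$ containing the origin, put
\[
h_\Lambda(y)=\sup_{\xi\in\Lambda}(-\xi\cdot y)\in[0,\infty].
\]

\begin{definition}\label{defcurve}
A \emph{real curve} is a map $\gamma\in\Sm$ such that $\gamma^*\in\R^d$ almost everywhere and $\gamma(0)\notin\R^d$. It is a \emph{$\Lambda$-curve} if
\[
A(\gamma)=\sup_{r<1}\int_\T h_\Lambda(\im\gamma_r)\de m<\infty .
\]
A function $\Omega\ge0$ satisfies the \emph{Krein condition for $\Lambda$} if
\[
\int_\T\Omega(\gamma^*)\de m=\infty\qquad\text{for every $\Lambda$-curve }\gamma .
\]
\end{definition}

The $\Lambda$-curves do not change if $\Lambda$ is dilated or replaced by its closed convex hull. For regular $\Omega$, adding a real vector to $\gamma$ does not affect the convergence of the integral. Two cases are of special interest.

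\begin{example}\label{excurves}
\begin{itemize}
\item[\rm(i)] If $\Lambda=\{0\}$, every real curve is a $\Lambda$-curve.
\item[\rm(ii)] If $\Lambda$ is a bounded neighbourhood of $0$, the $\Lambda$-curves are, up to real translations, the maps
\begin{equation}\label{herglotz}
\gamma_\tau(w)=i\int_\T\frac{s+w}{s-w}\de\tau(s),
\end{equation}
where $\tau$ is a finite singular $\R^d$-valued measure with $\tau(\T)\ne0$.
\end{itemize}
\end{example}
\begin{proof}
Item (i) is clear. In (ii), $h_\Lambda(y)$ is comparable to $|y|$. So $A(\gamma)<\infty$ means that $\im\gamma$ is the Poisson integral of a finite measure $\tau$, and then $\gamma\in\Sm$ by (B). By Fatou's theorem, $\im\gamma^*=0$ if and only if $\tau$ is singular. Finally $\im\gamma(0)=\tau(\T)$.
\end{proof}

Up to sign, $\gamma_\tau^*$ is the Hilbert transform $\tilde\tau$ of $\tau$. If $\tau$ is a single atom of mass $\theta\in\R^d$, we recover Krein's integral on a line:
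\begin{equation}\label{line}
\int_\T\Omega(\gamma_\tau^*)\de m=\frac1\pi\int_\R\frac{\Omega(t\theta)}{1+t^2}\de t .
\end{equation}

In the rest of this section $\Omega$ is regular and $\Lambda$ is a closed convex set containing $0$. For $n\ge1$ we set
\[
h_n=h_{\Lambda\cap\{|\xi|\le n\}},\qquad \rho_n(z)=n\log(1+|z|)+h_n(y).
\]
The functions $h_n$ are nonnegative, convex and $n$-Lipschitz, and they increase to $h_\Lambda$. The functions $\rho_n$ are psh and $2n$-Lipschitz.

We denote by $\E_\Lambda$ the space of entire functions $f$ such that $\log|f|\le n+\rho_n$ for some $n$. By the Paley--Wiener--Schwartz theorem, these are the superpositions of the $e_\xi$ given by distributions with compact support in $\Lambda$. In particular $\E_{\{0\}}$ is the space of polynomials.

\subsection{Curves as obstructions}

\begin{lemma}\label{jensen}
If $\gamma$ is a $\Lambda$-curve and $f\in\E_\Lambda$, then
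\[
\log|f(\gamma(0))|\le A(\gamma)+\int_\T\log|f(\gamma^*)|\de m .
\]
\end{lemma}
\begin{proof}
By subharmonicity,
\[
\log|f(\gamma(0))|\le A(\gamma)+\int\big(\log|f(\gamma_r)|-h_\Lambda(\im\gamma_r)\big)\de m .
\]
For some $n$ the integrand is at most $n+n\log(1+|\gamma_r|)$, which is uniformly integrable. Its upper limit as $r\to1$ is at most $\log|f(\gamma^*)|$. The claim follows from Fatou's lemma.
\end{proof}

If $Q\subset\R^d$ is a cube centred at $0$, we denote by $f_Q(z)$ the mean value of $f$ on $z+Q$. The map $f\mapsto f_Q$ preserves $\E_\Lambda$.

\begin{proposition}\label{obstruction}
Let $\gamma$ be a $\Lambda$-curve with $\int\Omega(\gamma^*)\de m<\infty$. Put $\theta=\im\gamma(0)$ and $\|f\|=\int_{\R^d}|f|e^{-\Omega}\de x$.
\begin{itemize}
\item[\rm(i)] For each cube $Q$ there is $C$ such that
\[
|f_Q(x)|+|f_Q(x+i\theta)|\le Ce^{C|x|^N}\|f\|,\qquad f\in\E_\Lambda,\ x\in\R^d .
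\]
\item[\rm(ii)] If $\psi$ is integrable with compact support, $f_j\in\E_\Lambda$ and $\|f_j-\psi\|\to0$, then $\psi=0$.
\end{itemize}
\end{proposition}
\begin{proof}
After a real translation we have $\gamma(0)=i\theta$. By (\ref{reg}), every $f$ with $\|f\|<\infty$ satisfies
\begin{equation}\label{mean}
|f_Q(x)|\le Ce^{C\Omega(x)}\|f\| .
\end{equation}
Again by (\ref{reg}), both $\Omega(x)$ and $\int\Omega(x+\gamma^*)\de m$ are at most $C(1+|x|^N)$. So (i) follows from (\ref{mean}) and from Lemma~\ref{jensen}, applied to $f_Q$ and the curve $x+\gamma$.

We prove (ii). Fix $Q$ and put $F_j=(f_j)_Q$. By (\ref{mean}), $F_j\to\psi_Q$ pointwise on $\R^d$. The function $\gamma^*$ is essentially unbounded, since otherwise (A) would give $\gamma(0)=\int\gamma^*\de m\in\R^d$. Hence, for each $x\in\R^d$, the functions $\log|F_j(x+\gamma^*)|$ tend to $-\infty$ on a set of positive measure. By (\ref{mean}) they have a common integrable majorant. Lemma~\ref{jensen} and Fatou's lemma now give
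\[
F_j(x+i\theta)\to0\qquad\text{for all }x\in\R^d .
\]
The function $w\mapsto F_j(x+w\theta)$ grows at most polynomially in the strip $0\le\im w\le1$. By Cauchy's theorem, for $s\in\R$,
\[
\int_\R F_j(x+t\theta)e^{-t^{2N}+ist}\de t=\int_\R F_j(x+t\theta+i\theta)e^{-(t+i)^{2N}+is(t+i)}\de t .
\]
Item (i) allows us to pass to the limit on both sides. Thus the continuous function $t\mapsto\psi_Q(x+t\theta)e^{-t^{2N}}$ has zero Fourier transform, and $\psi_Q(x)=0$. Since $x$ and $Q$ are arbitrary, $\psi=0$.
\end{proof}

\subsection{A plurisubharmonic envelope}

Until the end of Section~\ref{seccurves} we also assume (\ref{growth}). With $\omega$ as in Lemma~\ref{lip}, define
\[
G(z)=\omega(x)^N+|y|^N .
\]
Since $\omega$ is $1$-Lipschitz, for every $\eta>0$ there is $M_\eta$ such that
\begin{equation}\label{shift}
G(z+a)\le(1+\eta)G(z)+M_\eta|a|^N,\qquad z,a\in\C^d .
\end{equation}
Let $\U$ be the family of continuous psh functions $u$ on $\C^d$ such that
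\[
u\le G\qquad\text{and}\qquad u\le n+\rho_n\ \text{ for some }n .
\]
It contains $0$ and is closed under finite maxima. By (\ref{growth}) and $N\ge2$, it also contains $\rho_n-C_n$ for suitable constants $C_n\ge0$. Therefore the envelope $V=\sup_{u\in\U}u$ satisfies
\begin{equation}\label{lower}
0\le V\le G,\qquad \rho_n\le V+C_n\quad\text{for all }n .
\end{equation}

\begin{lemma}\label{envelope}
\begin{itemize}
\item[\rm(i)] The function $V$ is continuous and psh. On each compact set it is a uniform limit of elements of $\U$.
\item[\rm(ii)] Let $\kappa$ be continuous with compact support and $0\le\kappa\le G-V$. If $v$ is psh on $\C^d$ and $0\le v\le V+\kappa$, then $v\le V$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $u\in\U$ and $a\in\C^d$, then $\big(u(\cdot+a)-M_\eta|a|^N\big)/(1+\eta)$ belongs to $\U$ by (\ref{shift}). Hence (\ref{shift}) holds with $V$ in place of $G$, and $V$ is continuous. The approximation follows from Dini's theorem, since $\U$ is directed upwards. It implies that $V$ is psh.

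(ii) Let $Z$ be an open ball containing $\supp\kappa$, and let $\eta>0$. Convolving $v$ with a radial mollifier, we find a smooth psh function $v'\ge v$ with $v'\le V+\kappa+\eta$ on $\overline Z$. Choose $u\in\U$ with $u>V-\eta$ on $\overline Z$. Then $v'-2\eta<u$ near $\partial Z$. So the function equal to $\max(u,v'-2\eta)$ on $Z$, and to $u$ elsewhere, is continuous and psh. It belongs to $\U$ because $V+\kappa\le G$. Thus $v\le V+2\eta$ on $Z$, and the claim follows.
\end{proof}

Item (ii) allows us to find discs whose boundary lies mostly where $V$ is close to $G$. Fix $\delta>0$ and consider the open set
\[
U=\{z\in\C^d\mid G(z)<V(z)+\delta\}.
\]

\begin{lemma}\label{onedisc}
For all $z_0\in\C^d$ and $\eps>0$ there is a polynomial disc $q$ with $q(0)=0$ such that
\[
\int_\T V(z+q)\de m<V(z)+\eps,\qquad m\{z+q\notin U\}<\eps
\]
for all $z$ in a neighbourhood of $z_0$.
\end{lemma}
\begin{proof}
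Let $R>0$ and $0<\eta<1$. Take a continuous compactly supported function $0\le\chi\le1$ equal to $1$ for $|z|\le R$, and put $\kappa=\chi\min(G-V,\delta)$. By (C) for $\varphi=V+\kappa$ and by Lemma~\ref{envelope}(ii), there is a polynomial disc $q$ with $q(0)=0$ and
\[
\int(V+\kappa)(z_0+q)\de m<V(z_0)+\eta .
\]
Since $V$ is psh, $\int V(z_0+q)\de m\ge V(z_0)$. Hence $\int\kappa(z_0+q)\de m<\eta$. Now $\kappa=\delta$ on $\{|z|\le R\}\setminus U$, and $\log(1+|z|)\le V(z)+C_1$. Markov's inequality gives
\[
m\{z_0+q\notin U\}\le\frac\eta\delta+\frac{V(z_0)+1+C_1}{\log(1+R)} .
\]
For large $R$ and small $\eta$, both claimed inequalities hold at $z_0$. They persist near $z_0$, since $V$ is continuous and $z\mapsto m\{z+q\notin U\}$ is upper semicontinuous.
\end{proof}

\subsection{Construction of the curve}

We first iterate Lemma~\ref{onedisc} in order to remove the exceptional set.

\begin{proposition}\label{extremal}
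For all $\zeta\in\C^d$ and $\delta>0$ there is $f\in\Sm$ with $f(0)=\zeta$ and
\[
\int_\T G(f^*)\de m\le V(\zeta)+2\delta,\qquad \sup_{r<1}\int_\T V(f_r)\de m\le V(\zeta)+\delta .
\]
\end{proposition}
\begin{proof}
Put $\eps_k=2^{-k}\delta$ and $F_0\equiv\zeta$. We construct polynomial discs $F_k$, $k\ge1$, with $F_k(0)=\zeta$ and
\begin{align}
&\int V(F_k)\de m<\int V(F_{k-1})\de m+\eps_k,\label{it1}\\
&m\{F_k\notin U\}<\eps_k,\label{it2}\\
&m\{|F_k-F_{k-1}|\ge\eps_k\}<m\{F_{k-1}\notin U\}+\eps_k.\label{it3}
\end{align}
Suppose $F=F_{k-1}$ is given. The set $E=\{w\in\T\mid F(w)\notin U\}$ is compact. So there are a finite Borel partition $E_1,\dots,E_l$ of $E$ and discs $q_1,\dots,q_l$ such that $q_i$ satisfies the conclusion of Lemma~\ref{onedisc}, with $\eps=\eps_k$, at all points of $F(E_i)$. Put
\[
q(w,s)=\sum_{i=1}^l1_{E_i}(w)q_i(s),\qquad (w,s)\in\T^2 .
\]
Then (\ref{it1})--(\ref{it3}) hold with $F(w)+q(w,s)$ in place of $F_k$ and $m\times m$ in place of $m$.

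Lemma~\ref{gluing} in the appendix gives polynomial discs $p_j$, uniformly bounded on $\T$ and vanishing at $0$, such that the distribution of $(F,p_j)$ converges weakly to that of $(F,q)$. Condition (\ref{it1}) is a strict upper bound for the integral of a continuous function. Conditions (\ref{it2}) and (\ref{it3}) are strict upper bounds for the measures of closed sets. Hence $F_k=F+p_j$ satisfies all three for large $j$.

By (\ref{it2}), (\ref{it3}) and the Borel--Cantelli lemma, $F_k$ converges almost everywhere on $\T$ to a function with values in $\overline U$. By (\ref{it1}),
\begin{equation}\label{bound}
\int V(F_k)\de m\le V(\zeta)+\delta .
\end{equation}
For every Borel set $S\subset\T$ and every $n$, (\ref{lower}) then yields
\[
\int_S\log(1+|F_k|)\de m\le\frac{V(\zeta)+\delta+C_n\,m(S)}{n}.
\]
So the functions $\log(1+|F_k|)$ are uniformly integrable, and $(F_k)$ is a Cauchy sequence in $\Sm$ by Vitali's theorem. Let $f$ be its limit. By (A), $f(0)=\zeta$ and $f^*=\lim F_k$ almost everywhere.

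Since $G\le V+\delta$ on $\overline U$, the first claimed inequality follows from (\ref{bound}) and Fatou's lemma. For the second, subharmonicity gives $\int V((F_k)_r)\de m\le V(\zeta)+\delta$, and $(F_k)_r\to f_r$ uniformly.
\end{proof}

The penalty $|y|^N$ now serves to make the boundary values real.

\begin{proposition}\label{curve}
If $\Omega$ satisfies the Krein condition for $\Lambda$, then $V(z)\ge|y|^N$ for all $z\in\C^d$.
\end{proposition}
\begin{proof}
Suppose that $V(\zeta)+2\delta<|\im\zeta|^N$ for some $\zeta$ and some $\delta>0$. Let $f$ be given by Proposition~\ref{extremal}. Then $\omega(\re f^*)\in L^N(m)$, and $b=\im f^*$ satisfies
\[
\Big|\int b\de m\Big|\le\|b\|_{L^N}<|\im\zeta| .
\]
By (B) there is $g\in H^N$ with $\im g^*=b$. The map $\gamma=f-g$ belongs to $\Sm$ and has real boundary values. Moreover $\im\gamma(0)=\im\zeta-\int b\de m\neq0$. Hence $\gamma$ is a real curve. Since
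\[
\omega(\gamma^*)\le\omega(\re f^*)+|g^*|\in L^N(m),
\]
Lemma~\ref{lip} gives $\int\Omega(\gamma^*)\de m<\infty$.

To reach a contradiction, it remains to prove that $\gamma$ is a $\Lambda$-curve. Fix $n$. By (\ref{lower}),
\[
h_n(\im\gamma_r)\le h_n(\im f_r)+n|g_r|\le V(f_r)+C_n+n|g_r| .
\]
Since $V\ge0$, it follows that
\[
h_n(\im\gamma_r)\le V(f_r)+\min\big\{h_n(\im\gamma_r),\,C_n+n|g_r|\big\}.
\]
The minimum is bounded in $L^N(m)$ and tends to $0$ almost everywhere as $r\to1$. So its integral tends to $0$. The integral of the left hand side increases with $r$, by subharmonicity. Therefore
\[
\int h_n(\im\gamma_r)\de m\le V(\zeta)+\delta\qquad\text{for all }r<1 .
\]
Letting $n\to\infty$ we get $A(\gamma)\le V(\zeta)+\delta$.
\end{proof}

\subsection{Approximation}

\begin{theorem}\label{approx}
Let $\Omega$ be a regular function satisfying $(\ref{growth})$ and the Krein condition for a closed convex set $\Lambda\ni0$. For all $\xi\in\R^d$ and $\eps>0$ there are $f_j\in\E_\Lambda$ such that $f_j\to e_\xi$ locally uniformly on $\C^d$ and
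\[
\sup_{\R^d}|f_j-e_\xi|\,e^{-\eps\Omega}\to0 .
\]
\end{theorem}
\begin{proof}
Let $\beta=\min(1,\eps/3)$. Since $N\ge2$,
\[
I=\int_{\C^d}|e_\xi|^2e^{-2\beta|y|^N}(1+|z|^2)^{-d}<\infty .
\]
Take smooth functions $0\le\chi_j\le1$, equal to $1$ for $|z|\le j$ and to $0$ for $|z|\ge2j$, with $|\bar\partial\chi_j|\le C/j$. By Proposition~\ref{curve} and Lemma~\ref{envelope}(i), there is $u_j\in\U$ with $u_j\ge|y|^N-1$ for $|z|\le2j$.

Apply (D) with $\varphi=2\beta u_j+d\log(1+|z|^2)$ and $\alpha=e_\xi\bar\partial\chi_j$. We obtain $v_j$ such that $f_j=\chi_je_\xi-v_j$ is entire and
\begin{equation}\label{dbar}
\int|v_j|^2e^{-2\beta u_j}(1+|z|^2)^{-d-2}\le CI/j^2 .
\end{equation}
For some $n$ depending on $j$ we have $\beta u_j\le n+\rho_n$. So (\ref{dbar}) and the mean value inequality on unit balls show that $f_j\in\E_\Lambda$.

Next, $f_j-e_\xi=(\chi_j-1)e_\xi-v_j$ and $G\ge\max(u_j,|y|^N)$. Hence
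\[
\eta_j^2:=\int|f_j-e_\xi|^2e^{-2\beta G}(1+|z|^2)^{-d-2}\to0 .
\]
By (\ref{shift}), $G\le2G(z)+M_1$ on the unit ball centred at $z$. The mean value inequality and (\ref{growth}) give
\[
|f_j(z)-e_\xi(z)|\le C\eta_j(1+|z|)^{d+2}e^{2\beta G(z)}\le C\eta_j\,e^{3\beta G(z)},
\]
with $C$ independent of $j$. Both claims follow, because $G\le\Omega$ on $\R^d$.
\end{proof}

\section{Density: main results}\label{secmain}

\subsection{Translation invariant kernels}

\begin{theorem}\label{kernels}
Let $\mu$ be a regular measure with potential $\Omega$. Let $K$ have spectrum $\Lambda$, where $\Lambda$ is a neighbourhood of $0$ which is bounded or convex. The following statements are equivalent.
\begin{itemize}
\item[\rm(a)] $\hh_K$ is dense in $L^2(\mu;\Y)$.
\item[\rm(b)] $\hh_K$ is dense in $L^p(\mu;\Y)$ for all $1\le p<\infty$.
\item[\rm(c)] The closure of $\hh_K$ in $L^1(\mu;\Y)$ contains a nonzero function with compact support.
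\item[\rm(d)] $\Omega$ satisfies the Krein condition for $\Lambda$.
\end{itemize}
In this case, {\rm(b)} also holds for every probability measure $\nu$ such that $\int e^{\eps_0\Omega}\de\nu<\infty$ for some $\eps_0>0$.
\end{theorem}
\begin{proof}
Let $\Gamma$ be the closed convex hull of $\Lambda$. By assumption, $\lambda\Gamma\subset\Lambda\subset\Gamma$ for some $\lambda>0$. It is clear that (b) implies (a) and that (a) implies (c).

Assume (c), and let $\psi$ be such a function. Choose $v\in\Y$ with $\scal{\psi(\cdot)}{v}\ne0$. By (\ref{feature}), for $f\in\hh_K$ the function $\scal{f(\cdot)}{v}$ is the integral of $e_\xi$ against a finite complex measure on $\Lambda$. So it lies in the closed span of $\{e_\xi\mid\xi\in\Lambda\}\subset\E_\Gamma$ in $L^1(\mu)$. The same is then true of $\scal{\psi(\cdot)}{v}$, and Proposition~\ref{obstruction}(ii) gives (d).

Assume (d). Fix $p$, and let $\nu$ be either $\mu$ or a measure as in the last claim. Let $\phi\in L^{p'}(\nu;\Y)$ annihilate $\hh_K$, and put $\Phi(\xi)=\int e_{-\xi}\,\phi\de\nu$. By (\ref{feature}) and Fubini's theorem,
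\[
\int\scal{g(\xi)}{B(\xi)^{1/2}\Phi(\xi)}\de\hat\nu(\xi)=0\qquad\text{for all }g\in L^2(\hat\nu;\Y).
\]
Since $B(\xi)$ is injective almost everywhere and $\Phi$ is continuous, $\Phi=0$ on $\Lambda$. Thus, for each $v\in\Y$, the measure ${\rm d}\sigma=\scal{v}{\phi}\de\nu$ annihilates $e_\xi$ for all $\xi\in\Lambda$. We must show that $\sigma=0$.

Put $\Gamma'=\frac\lambda2\Gamma$ and $\Omega'=\Omega+|x|^{1/2}$. The function $\Omega'$ is regular, and it satisfies (\ref{growth}) and the Krein condition for $\Gamma'$. Choose a nonzero function $b$ of Gevrey class $3/2$ supported in a ball contained in $\Gamma'$. Then $S=\int e_\xi\,b(\xi)\de\xi$ satisfies $|S(x)|\le Ce^{-|x|^{1/2}}$. Write $S_a=S(\cdot-a)$ for $a\in\R^d$. We have
\[
e^{\eps\Omega'}S_a\in L^p(\nu),
\]
where $\eps=1/(2p)$ if $\nu=\mu$, and $\eps=\min(1,\eps_0/p)$ otherwise.

Given $\xi_0\in\R^d$, Theorem~\ref{approx} therefore provides $f_j\in\E_{\Gamma'}$ with $f_jS_a\to e_{\xi_0}S_a$ in $L^p(\nu)$. Each $f_jS_a$ is of the form $\int e_\xi\,b_j(\xi)\de\xi$, where $b_j$ is smooth and has compact support in $\Gamma'+\Gamma'\subset\Lambda$. Hence $\int f_jS_a\de\sigma=0$, and in the limit $\int e_{\xi_0}S_a\de\sigma=0$. Since $\xi_0$ is arbitrary, $S_a\sigma=0$. Since $a$ is arbitrary, $\sigma=0$.
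\end{proof}

For a regular measure, the bandwidth and the shape of a band-limited kernel thus play no role.

\begin{corollary}\label{band}
Let $\mu$ be a regular measure with potential $\Omega$. The following statements are equivalent.
\begin{itemize}
\item[\rm(a)] $\hh_K$ is dense in $L^2(\mu;\Y)$ for some $K$ with bounded spectrum.
\item[\rm(b)] $\hh_K$ is dense in $L^2(\mu;\Y)$ for every $K$ whose spectrum has an interior point.
\item[\rm(c)] $\int_\T\Omega(\tilde\tau)\de m=\infty$ for every finite singular $\R^d$-valued measure $\tau$ on $\T$ with $\tau(\T)\ne0$.
\end{itemize}
\end{corollary}
\begin{proof}
By Example~\ref{excurves}, (c) is the Krein condition for any ball $\Gamma$ centred at $0$. In the previous proof, its necessity used only $\Lambda\subset\Gamma$, and its sufficiency used only $\lambda\Gamma\subset\Lambda$. Hence (a) implies (c), and (c) implies (b) after a translation of the spectrum. Clearly (b) implies (a).
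\end{proof}

\subsection{Polynomials and the moment problem}

A measure with finite moments is \emph{determinate} if no other positive measure on $\R^d$ has the same moments. In the next theorem, (e) is Bernstein's approximation property, while (f) and (g) extend the criteria of Mergelyan and Hamburger. Condition (g) involves only the moments of $\mu$.

\begin{theorem}\label{moments}
Let $\mu$ be a regular measure with potential $\Omega$ and finite moments. Let $(P_\alpha)$ be a basis of the polynomials which is orthonormal in $L^2(\mu)$, and let $Q=[-\frac12,\frac12]^d$. The following statements are equivalent.
\begin{itemize}
\item[\rm(a)] $\mu$ is determinate.
\item[\rm(b)] The polynomials are dense in $L^p(\mu)$ for all $1\le p<\infty$.
\item[\rm(c)] Their closure in $L^1(\mu)$ contains a nonzero function with compact support.
\item[\rm(d)] $\int_\T\Omega(\gamma^*)\de m=\infty$ for every real curve $\gamma$.
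\item[\rm(e)] For every continuous $\psi$ with compact support there are polynomials $f_j$ with $\sup_{\R^d}|f_j-\psi|e^{-\Omega}\to0$.
\item[\rm(f)] For every $z\in\C^d\setminus\R^d$,
\[
\sup\{|f(z)|\mid f\text{ polynomial},\ |f|\le e^{\Omega}\text{ on }\R^d\}=\infty .
\]
\item[\rm(g)] For every $y\in\R^d\setminus\{0\}$,
\[
\sum_\alpha\Big|\int_QP_\alpha(x+iy)\de x\Big|^2=\infty .
\]
\end{itemize}
In this case, {\rm(a)} and {\rm(b)} also hold for every probability measure $\nu$ such that $\int e^{\eps_0\Omega}\de\nu<\infty$ for some $\eps_0>0$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lip}, (\ref{growth}) holds. We use Section~\ref{seccurves} with $\Lambda=\{0\}$.

Assume (d), and let $\nu$ be $\mu$ or a measure as in the last claim. Given $p$, we have $e^{\eps\Omega}\in L^p(\nu)$ for small $\eps$. By Theorem~\ref{approx}, every $e_\xi$ is a limit of polynomials in $L^p(\nu)$, and (b) follows. Then (a) follows from Fuglede's theorem that density of the polynomials in $L^p(\nu)$ for some $p>2$ implies determinacy \cite{fuglede}, see also \cite[Section~3]{ps}.

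A function $\psi$ as in (e) is a locally uniform limit of uniformly bounded trigonometric polynomials. Since $\Omega\to\infty$, Theorem~\ref{approx} gives (e). The same theorem shows that the supremum in (f) is at least $\frac12e^{-\xi\cdot y}$ for all $\xi$, which gives (f).

If the series in (g) converged for some $y\ne0$, we would have $|f_Q(iy)|\le C\|f\|_{L^2(\mu)}$ for all polynomials $f$. By Theorem~\ref{approx} this would extend to $f=e_\xi$, that is,
\[
e^{-\xi\cdot y}\prod_{k=1}^d\Big|\frac{\sin(\xi_k/2)}{\xi_k/2}\Big|\le C\qquad\text{for all }\xi\in\R^d .
\]
This is false, so (g) holds. Clearly (b) implies (c). Thus (d) implies all the other statements.

Assume now that a real curve $\gamma$ violates (d). Then (f) fails at $\gamma(0)$ by Lemma~\ref{jensen}. Statements (g) and (c) fail by items (i) and (ii) of Proposition~\ref{obstruction}. The convergence in (e) implies convergence in $L^1(e^{-2\Omega}{\rm d}x)$, so (e) fails by the same proposition applied to $2\Omega$. Finally, the polynomials are not dense in $L^1(\mu)$. So (b) fails, and they are annihilated by a nonzero real function $\phi$ with $|\phi|\le1$. The measure $(1+\phi)\mu$ has the moments of $\mu$, and (a) fails.
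\end{proof}

\begin{corollary}
Let $K(x,t)=\sum_{n\ge0}a_n(x\cdot t)^n$ be everywhere convergent, with all $a_n>0$. Let $\mu$ be regular with $\int K(x,x)\de\mu(x)<\infty$. Then $\hh_K$ is dense in $L^2(\mu)$ if and only if $\mu$ satisfies the conditions of Theorem~$\ref{moments}$.
\end{corollary}
\begin{proof}
The moments of $\mu$ are finite, and the inclusion of $\hh_K$ in $L^2(\mu)$ is bounded. The monomials form an orthogonal basis of $\hh_K$. So $\hh_K$ and the polynomials have the same closure in $L^2(\mu)$.
\end{proof}

For inputs affected by Gaussian noise, the regularity assumption is automatic.

\begin{corollary}
Let $\nu$ be any probability measure on $\R^d$, and let $\nu_t$ be as in Example~$\ref{exreg}$. Theorem~$\ref{kernels}$ applies to $\nu_t$, and so does Theorem~$\ref{moments}$ if $\nu$ has finite moments. In both cases the answer does not depend on $t>0$.
\end{corollary}
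\begin{proof}
By Example~\ref{exreg}, $\nu_t$ is regular. By (\ref{noise}), the Krein condition for $\Omega_t$ does not depend on $t$.
\end{proof}

\section{Examples}\label{secex}

We start with a class of symmetric unimodal densities for which the criterion reduces to one-dimensional integrals.

\begin{example}\label{unimodal}
Let $\mu$ be regular. Suppose that its potential $\Omega$ is even, has convex sublevel sets, and satisfies $\Omega(\lambda x)\ge\lambda^\alpha\Omega(x)$ for all $\lambda\ge1$ and some $\alpha>0$. Then determinacy of $\mu$, and density of $\hh_K$ in $L^2(\mu)$ for the sinc kernel, are both equivalent to
\begin{equation}\label{lines}
\int_1^\infty\frac{\Omega(t\theta)}{t^2}\de t=\infty\qquad\text{for all }\theta\in\R^d\setminus\{0\}.
\end{equation}
\end{example}
\begin{proof}
Since $\Omega\to\infty$, we have $\Omega(x)\ge c|x|^\alpha$ for large $x$, and the moments are finite. Necessity of (\ref{lines}) follows from (\ref{line}) and Theorems~\ref{kernels} and~\ref{moments}. For sufficiency, let $\gamma$ be a real curve with $\gamma(0)=i\theta$ and $\int\Omega(\gamma^*)\de m<\infty$. We show that the integral in (\ref{lines}) converges.

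For $n\ge n_0$, the set $S_n=\{\Omega\le n\}$ is a bounded symmetric convex neighbourhood of $0$. Let $r_n=\sup\{r\mid r\theta\in S_n\}$. Choose $\xi_n$ with $\xi_n\cdot\theta=1/r_n$ and $|\xi_n\cdot x|\le1$ on $S_n$. If $1\le\lambda<|\xi_n\cdot x|$, then $x/\lambda\notin S_n$, so that $\Omega(x)>\lambda^\alpha n$. Hence $|\xi_n\cdot x|>1$ implies $n<\Omega(x)$ and $|\xi_n\cdot x|\le(\Omega(x)/n)^{1/\alpha}$.

Let $g(w)=\log|w+\sqrt{w^2-1}|\ge0$ be the Green function of $\C\setminus[-1,1]$, extended by $0$ on $[-1,1]$. It is continuous and subharmonic, and $g(w)\le\log(1+2|w|)$. For real $|t|>1$ we have $g(t)\le\log(2|t|)$. Thus, for $x\in\R^d$,
\[
\sum_{n\ge n_0}g(\xi_n\cdot x)\le\int_0^{\Omega(x)}\Big(\log2+\frac1\alpha\log\frac{\Omega(x)}{s}\Big)\de s=\Big(\log2+\frac1\alpha\Big)\Omega(x).
\]
On the other hand, since $\gamma\in\Sm$,
\[
\operatorname{arcsinh}(1/r_n)=g(\xi_n\cdot\gamma(0))\le\int g(\xi_n\cdot\gamma^*)\de m .
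\]
Summing over $n$ we find $\sum1/r_n<\infty$. Finally $\Omega(t\theta)\le n_0+\#\{n\ge n_0\mid r_n\le t\}$, so the integral in (\ref{lines}) is at most $n_0+\sum1/r_n$.
\end{proof}

Already this case goes beyond the criteria based on marginals \cite{nuss,pet,dejeu}.

\begin{example}
On $\R^2$, let $v_j=(\cos\frac1j,\sin\frac1j)$, $R_j=2^{j^2}$, $a(t)=\min(t^2,t^{1/3})$ and
\[
\Omega(x)=\sup_{j\ge1}R_j\,a\big(|x\cdot v_j|/R_j\big).
\]
The measure $\mu$ with potential $\Omega$ is determinate, and the space of the sinc kernel is dense in $L^2(\mu)$. However, the projection of $\mu$ on every line is indeterminate.
\end{example}
\begin{proof}
The function $\Omega$ is $2$-Lipschitz, and the terms $j=1,2$ make $e^{-\Omega}$ integrable. Example~\ref{unimodal} applies with $\alpha=1/3$. For a unit vector $\theta$ we have $s_j=|\theta\cdot v_j|\ge c/j$ for large $j$. The intervals $[R_j/s_j,2R_j/s_j]$ are eventually disjoint, and $\Omega(t\theta)\ge R_j$ on the $j$-th one. This interval contributes at least $s_j/2$ to the integral in (\ref{lines}), which therefore diverges.

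Let $\eta$ be a unit vector and $T_j=(R_{j-1}R_j)^{1/2}$. For large $j$ and $T_j\le|t|\le T_{j+1}$, the point $x_t$ with $x_t\cdot v_j=0$ and $x_t\cdot\eta=t$ satisfies $|x_t|\le Cj|t|$. Since $\Omega$ is Lipschitz, the density $\pi_\eta$ of the projection satisfies
\[
-\log\pi_\eta(t)\le C+\Omega(x_t)\le C+R_{j-1}^{2/3}|x_t|^{1/3}+|x_t|^2/R_{j+1}.
\]
On this range of $t$, the integral of the last two terms against $t^{-2}{\rm d}t$ is at most
\[
Cj^{1/3}(R_{j-1}/R_j)^{1/3}+Cj^2(R_j/R_{j+1})^{1/2}.
\]
These numbers are summable, so the projection is indeterminate by Krein's theorem.
\end{proof}

The last example shows that, in general, the curves cannot be replaced by straight lines.

\begin{example}
There is a measure $\mu$ on $\R^2$, with finite moments and Lipschitz potential $\Omega$, such that Krein's integral diverges on every half-line, while $\mu$ is indeterminate and no kernel with bounded spectrum has $\hh_K$ dense in $L^2(\mu;\Y)$.
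\end{example}
\begin{proof}
Let $\delta_j=4^{-j}$, and let $L_j$ be the union of the two lines spanned by $(1,\delta_j)$ and $(\delta_j,1)$. Each vector of $L_j$ in the positive quadrant is the sum of two vectors of $L_{j+1}$ in the positive quadrant.

We construct finitely supported measures $\tau_j$ on $\T$, with total mass $(1,\delta_1)$, whose atoms are vectors of $L_j$ in the positive quadrant. We also construct continuous compactly supported functions $\Omega_j$. Writing $\gamma_j=\gamma_{\tau_j}$ as in (\ref{herglotz}), we require
\begin{equation}\label{small}
\int\Omega_i(\gamma_j^*)\de m<2^{-i}\qquad\text{for }i\le j .
\end{equation}
Let $\tau_1$ be a single atom. Suppose that $\tau_j$ and $\Omega_1,\dots,\Omega_{j-1}$ are given. Near an atom of mass $v$, the function $\gamma_j^*$ is a real multiple of $v$ plus a bounded term. So $\dist(\gamma_j^*,L_j)$ is bounded. Put
\[
\Omega_j(x)=\chi_j(|x|)\dist(x,L_j),
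\]
where $0\le\chi_j\le1$ is smooth with compact support, $t|\chi_j'(t)|\le1$ and $\int\chi_j(t)\,{\rm d}t/t\ge1/\delta_j$. We place the support of $\chi_j$ beyond the previous ones, and so far from $0$ that (\ref{small}) holds for $i=j$. We also choose a closed neighbourhood $Z_j$ of $\supp\tau_j$ with $m(Z_j)<2^{-j}$.

To define $\tau_{j+1}$, split each atom of $\tau_j$ into two vectors of $L_{j+1}$ in the positive quadrant, and move one of them to a new nearby point. As the displacements tend to $0$, $\gamma_{j+1}^*\to\gamma_j^*$ almost everywhere. So for small displacements the inequalities (\ref{small}) with $i\le j$ hold for $\gamma_{j+1}$, and $\supp\tau_{j+1}$ stays in the interior of $Z_1,\dots,Z_j$.

The components of $\tau_j$ are positive measures of fixed mass. Hence a subsequence converges weakly to a measure $\tau$ with $\tau(\T)\ne0$. It is singular, being supported in the null set $\bigcap_iZ_i$. Outside this set, $\gamma_j^*\to\gamma_\tau^*$ along the subsequence. Thus $\int\Omega_i(\gamma_\tau^*)\de m\le2^{-i}$ for all $i$. Define
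\[
\Omega(x)=(1+|x|)^{1/2}+\sum_j\Omega_j(x).
\]
This function is Lipschitz, since the $\Omega_j$ are $2$-Lipschitz and have disjoint supports. As $\gamma_\tau\in H^{1/2}$, we get $\int\Omega(\gamma_\tau^*)\de m<\infty$. Corollary~\ref{band} and Theorem~\ref{moments} give non-density and indeterminacy.

On the other hand, for a unit vector $\theta$ we have $\dist(\theta,L_j)\ge\delta_j/2$ for large $j$. Hence $\int_0^\infty\Omega_j(t\theta)t^{-2}\de t\ge1/2$, and (\ref{lines}) holds. Since $\Omega$ is Lipschitz, the integral also diverges on all half-lines not issuing from the origin.
\end{proof}

\appendix
\section{Gluing discs}

Here we prove the lemma used in Proposition~\ref{extremal}. The construction is taken from \cite{poletsky,bs}.

\begin{lemma}\label{gluing}
Let $F,q_1,\dots,q_l$ be polynomial discs with $q_i(0)=0$. Let $E_1,\dots,E_l$ be disjoint Borel subsets of $\T$, and put $q(w,s)=\sum_i1_{E_i}(w)q_i(s)$. There are polynomial discs $p_j$, uniformly bounded on $\T$ and with $p_j(0)=0$, such that the distribution of $(F,p_j)$ under $m$ converges weakly to the distribution of $(F(w),q(w,s))$ under $m\times m$.
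\end{lemma}
\begin{proof}
Let $t_{i,k}$ be the Fej\'er mean of degree $k$ of $1_{E_i}$, and set
\[
q^{(k)}(w,s)=\sum_it_{i,k}(w)q_i(s).
\]
These functions are continuous and uniformly bounded on $\T^2$, and they converge to $q$ almost everywhere. If $n>k$, then $w\mapsto q^{(k)}(w,w^n)$ is a polynomial disc vanishing at $0$.

As $n\to\infty$, the distribution of $(w,w^n)$ under $m$ converges weakly to $m\times m$, as one sees by integrating the characters of $\T^2$. Hence the distribution of $(F(w),q^{(k)}(w,w^n))$ converges to that of $(F,q^{(k)})$. All these measures live on one compact set, where weak convergence of probability measures is metrizable. A diagonal choice $n=n(k)$ completes the proof.
\end{proof}

\end{document}
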